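\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathscr{M}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\U}{\mathscr{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Sch}{\mathrm{Sch}}
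\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\APerf}{APerf}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Elimination of indeterminacy and the properness of unbounded moduli stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stack of coherent sheaves on a proper scheme, the stack of perfect complexes on a smooth projective variety, and the stack of all curves are neither separated nor quasi-compact. We show that they nevertheless satisfy the main theorems on proper morphisms, including formal GAGA, complex analytic GAGA, and proper base change. No stability condition is involved.

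These results follow from one criterion: it suffices that every family over a quasi-projective base extends, not necessarily uniquely, to some compactification of the base. For algebraic stacks the criterion also gives Deligne's bound on weights and, in the smooth case in characteristic zero, the degeneration of the Hodge--de Rham spectral sequence. For stacks of finite type it implies formal properness in the sense of Halpern-Leistner and Preygel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A separated scheme $X$ of finite type over a field is proper if and only if every rational map from a projective scheme to $X$ becomes a morphism after a blowup. It is enough to test this on curves. Without separatedness, limits along curves say very little:

\begin{ex}\label{ex:first}
Let $X$ be $\bP^1$ with a doubled origin. Every map from a punctured smooth curve to $X$ extends, but $H^1(X,\cO_X)$ is infinite dimensional. Every $\bG_a$-torsor on a punctured curve extends, but $B\bG_a$ fails the Grothendieck existence theorem \cite[Ex.~1.2.5]{HLP}.

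Both defects can be seen on surfaces. Blow up $\bP^1\times\bP^1$ at $(0,0)$ and $(0,\infty)$, and remove the strict transform of $\{0\}\times\bP^1$. The fiber over $0$ is now a disjoint union of two lines, which we can send to the two origins of $X$. This map extends over no blowup, because the fiber over $0$ in a blowup is connected. Similarly, the $\bG_a$-torsor on $\bA^2\setminus\{0\}$ with cocycle $1/xy$ extends over no blowup of $\bA^2$, because a smooth modification of $\bA^2$ has $H^1(\cO)=0$.
\end{ex}

This paper shows that the phenomenon is general. If families over bases of \emph{every} dimension can be compactified, then the main consequences of properness hold. One needs neither uniqueness of limits nor quasi-compactness.

Halpern-Leistner and Preygel \cite{HLP} looked for a notion of properness suited to the stacks of moduli theory. They called a finitely presented morphism \emph{formally proper} if it satisfies the Grothendieck existence theorem universally, and they verified this for many quotient stacks from geometric invariant theory. The moduli stacks themselves, before a stability condition is imposed, are usually not of finite type. On the other hand, the flattening theorem of Raynaud and Gruson \cite{RG} compactifies their families. Our results therefore apply to them directly.

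\subsection{The extension property}

Fix a noetherian ring $R$. We will consider algebraic stacks locally of finite type over $R$, and more generally \emph{homogeneous moduli functors} (see \S\ref{ssec:conventions}). The latter include higher stacks, as well as some stacks which are not algebraic.

\begin{defn}\label{def:E}
A moduli functor $\M$ has the \emph{extension property}, or satisfies (E), if every morphism from a quasi-projective $R$-scheme to $\M$ factors through a projective $R$-scheme.
\end{defn}

Equivalently, the indeterminacy of any rational map from a projective scheme to $\M$ can be eliminated by a blowup (Lemma~\ref{lem:E}). Following \cite{HLP}, we write $\APerf$ for the $\infty$-category of almost perfect complexes. A stack $\Y$ is \emph{complete} along a closed subset if restriction to the formal completion, $\APerf(\Y)\to\APerf(\widehat{\Y})$, is an equivalence.

\begin{thm*}[Corollaries~\ref{cor:formal} and~\ref{cor:analytic}]
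Let $\M$ be a homogeneous moduli functor over $R$ satisfying \textup{(E)}.
\begin{enumerate}
\item If $\Y$ is a noetherian algebraic derived $R$-stack which is complete along $Z\subset|\Y|$, then $\M\times_R\Y$ is complete along the preimage of $Z$.
\item If $R=\bC$, then $\APerf(\M)\to\APerf(\M^{\an})$ is an equivalence.
\end{enumerate}
In particular, an algebraic stack of finite type satisfying \textup{(E)} is formally proper.
\end{thm*}

The cohomological consequences of properness hold as well. For a stack which is not quasi-compact, finiteness and purity are statements about the inverse system of its quasi-compact open substacks.

\begin{thm*}[Theorems~\ref{thm:basechange} and~\ref{thm:cohomology}]
Let $\M$ be an algebraic stack satisfying \textup{(E)}, and let $\U\subset\M$ be a quasi-compact open substack.
\begin{enumerate}
\item For $F\in\Coh(\M)$, the image of $H^i(\M,F)\to H^i(\U,F)$ is a finite $R$-module.
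\item If $R$ is henselian local and $n$ is invertible in $R$, then a sheaf of $\bZ/n$-modules has the same \'etale cohomology on $\M$ as on its special fiber.
\item If $R$ is a finite field, $\M$ has affine stabilizers, and $\cF$ is an $\ell$-adic complex which is pure of weight $w$, then the image of $H^i(\M_{\bar R},\cF)\to H^i(\U_{\bar R},\cF)$ is pure of weight $w+i$.
\item If $\M$ is smooth over a field of characteristic $0$, then its Hodge--de Rham spectral sequence degenerates.
\end{enumerate}
\end{thm*}

The key construction is a \emph{projective join} (Proposition~\ref{prop:join}). Given a finite diagram of affine schemes over $\M$, it produces a single quasi-projective scheme over $\M$ on which the cohomology of the diagram is detected. Compactifying this one scheme compactifies the whole diagram, up to homotopies parameterized by projective spaces. This is enough for cohomology. To algebraize sheaves, we must also show that an algebraization is constant along these homotopies. We do so in Proposition~\ref{prop:constant}, using infinitesimal neighborhoods of the diagonal of $\bP^n$.

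\subsection{Applications}

\begin{thm*}[Theorem~\ref{thm:examples}]
The following are homogeneous moduli functors satisfying \textup{(E)}:
\begin{enumerate}
\item the stack of coherent sheaves on a proper algebraic space;
\item the stack of vector bundles on a smooth projective curve;
\item the higher stack of perfect complexes on a smooth projective scheme;
\item the stack of all proper algebraic spaces, and the stack of all curves.
\end{enumerate}
\end{thm*}

In (1) the algebraic space can be replaced by any of the formally proper stacks for which \cite{HLP} constructs a stack of coherent sheaves. So passing from a stack to its stack of sheaves preserves the Grothendieck existence theorem.

\begin{ex}
Suppose that a rule attaches a holomorphic vector bundle on $T^{\an}$ to every proper flat algebraic space $X\to T$ with $T$ of finite type over $\bC$, compatibly with base change. Then it is the analytification of a unique algebraic rule. The same holds for rules defined on flat families of coherent sheaves on a fixed proper scheme. The stack of proper algebraic spaces is not algebraic, because formal deformations of its \emph{points} need not be effective. Formal almost perfect \emph{complexes} on it are nevertheless always effective.
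\end{ex}

\begin{ex}
Property (E) passes to closed substacks. So over a finite field, the intersection cohomology of every integral closed substack of the stack of coherent sheaves on a proper algebraic space is an inverse limit of pure finite dimensional spaces.
\end{ex}

\begin{ex}
The stack of sheaves of length $n$ on a proper algebraic space is of finite type and satisfies (E), so it is formally proper over any noetherian ring. The same is true of the stack of finite flat algebras of rank $n$. No linear reductivity is needed.
\end{ex}

\subsubsection{Comparison with previous results}
Formal GAGA is known for proper stacks \cite{Ol}, for good moduli space morphisms under a resolution hypothesis \cite{GZB,AHR}, for cohomologically projective stacks and their proper quotients \cite{HLP}, and for certain quotients in positive characteristic \cite{AHL}. See \cite{PY} for analytic GAGA on proper stacks, and \cite{HaL} for recent finiteness theorems. The degeneration of the Hodge--de Rham spectral sequence is due to Teleman \cite{Te} for suitably stratified quotients and for stacks of bundles on a curve, and to Kubrak and Prikhodko \cite{KP} under a spreading out hypothesis. Kinjo \cite{Ki} proved purity for good moduli space morphisms. The usual approach to an unbounded stack is through a Harder--Narasimhan stratification; see \cite{AH} for a survey. We do not know of an earlier result deducing such theorems from the existence of compactifications of families alone.

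For sheaves on a \emph{projective} scheme one can argue more directly, because bounded families lie in open substacks of stacks $\mathrm{Quot}/\mathrm{GL}_N$. That argument is not available for non-projective schemes, for complexes, or for the stack of proper spaces.

Our join is a variant of Milnor's join and of Totaro's approximation of $BG$ by schemes \cite{To}. Projective spaces serve as homotopies in \cite{AHI}. Lemma~\ref{lem:stratified} is a form of the classical fact that stratified bundles on projective space are trivial.

\subsection{Context, conventions, and further questions}\label{ssec:conventions}

\subsubsection{Notation}
We write $\Sch$ for the category of separated $R$-schemes of finite type. Products are over $R$. A \emph{moduli functor} is a Zariski sheaf of $\infty$-groupoids on $\Sch$, and colimits are formed in this category of sheaves. The sheaf condition amounts to $\M(\emptyset)\simeq\ast$ and the Mayer--Vietoris property. Filtered colimits are therefore computed objectwise.

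We extend a moduli functor to all quasi-compact separated $R$-schemes by the rule $\M(\varprojlim T_\lambda)=\varinjlim\M(T_\lambda)$, for cofiltered systems with affine transition maps. We call $\M$ \emph{homogeneous} if
\[
\M(A\times_{A_0}B)\xrightarrow{\ \simeq\ }\M(A)\times_{\M(A_0)}\M(B)
\]
for all maps of $R$-algebras $A\to A_0\leftarrow B$ such that the first is surjective with nilpotent kernel. An algebraic stack $\M$ is always assumed quasi-separated and locally of finite type over $R$. Algebraic stacks are homogeneous \cite[Tag 0CXN]{SP}. So are Artin $n$-stacks, by their deformation theory.

A sheaf $\Phi$ on $\Sch_{/\M}$ extends to all moduli functors $K$ over $\M$ by $\Phi(K)=\varprojlim_{T\to K}\Phi(T)$. This extension takes colimits to limits. If $\Phi$ has smooth descent and $K$ is an algebraic stack, it is the usual value of $\Phi$ on $K$. Complexes are indexed cohomologically, and pullbacks of complexes are derived.

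\subsubsection{Further questions}
Property (E) is sufficient for formal properness, but it is not necessary. It fails for $B(\bZ/2)$, although Corollary~\ref{cor:covers} brings all proper stacks within reach. In particular, we answer the degeneration question \cite[Question~1.3.3]{HLP} only for stacks satisfying (E). We also do not prove that mapping stacks out of an unbounded stack are algebraic.

\begin{quest}
Does the stack of objects in an arbitrary smooth and proper dg category satisfy \textup{(E)}?
\end{quest}

\begin{quest}
Does the stack of all local complete intersection curves satisfy \textup{(E)}? This stack is smooth, so a positive answer would give it a degenerate Hodge--de Rham spectral sequence.
\end{quest}

\section{Projective joins}

\subsection{First properties of (E)}

If $V\subset\overline V$ is open, a blowup of $\overline V$ is \emph{$V$-admissible} if its center is disjoint from $V$.

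\begin{lem}\label{lem:E}
The following are equivalent for a moduli functor $\M$:
\begin{enumerate}
\item $\M$ satisfies \textup{(E)};
\item every map from a quasi-projective scheme to $\M$ factors through a proper algebraic space;
\item if $V$ is open in a projective scheme $\overline V$, then every map $V\to\M$ extends to a $V$-admissible blowup of $\overline V$.
\end{enumerate}
If $\M$ satisfies \textup{(E)}, then so does any retract of $\M$, and so does any $\M'$ with a map $\M'\to\M$ representable by proper algebraic spaces.
\end{lem}

\begin{proof}
Clearly $(3)\Rightarrow(1)\Rightarrow(2)$. If $V\to\M$ factors through a proper algebraic space $P$, then the closure of the graph in $\overline V\times P$ is proper over $\overline V$ and an isomorphism over $V$. It is dominated by a $V$-admissible blowup \cite[5.7.12]{RG}, so $(2)\Rightarrow(3)$. The claim about retracts is immediate. Given $V\to\M'$, factor $V\to\M$ through a projective scheme $P$. Then $V\to\M'$ factors through the proper algebraic space $P\times_\M\M'$.
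\end{proof}

\subsection{The join of a finite diagram}

A \emph{cube} $X$ consists of a finite set $I$ and a diagram of affine schemes $X_F=\Spec A_F$ in $\Sch$, indexed by the nonempty subsets $F\subset I$, with maps $X_F\to X_G$ for $G\subset F$. We allow $X_F$ to be empty. Let $|X|=\colim_F X_F$.

For $G\subset I$, let $\bP^G=\Proj R[x_i\mid i\in G]$. An inclusion $G\subset G'$ gives a linear embedding $\bP^G\subset\bP^{G'}$. Order the pairs of nonempty subsets by $(G\subset F)\le(G'\subset F')$ if $G\subset G'\subset F'\subset F$, and define
\[
\widetilde X:=\colim_{G\subset F}X_F\times\bP^G\ \xrightarrow{\ \pi\ }\ \colim_{G\subset F}X_F\simeq|X|.
\]
The last equivalence holds because the projection from a twisted arrow category is cofinal. Informally, $\widetilde X$ is the geometric realization of $X$ with simplices replaced by projective spaces.

\begin{prop}\label{prop:join}
For any cube $X$, the map $\pi$ factors as $\widetilde X\to V\to|X|$ with $V$ a quasi-projective $R$-scheme.
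\end{prop}

\begin{proof}
Set $A_\emptyset=R$, and consider the ring
\[
B=\bigoplus_{a\in\mathbf N^I}A_{\supp a}\cdot x^a .
\]
Its product is given by the maps $A_{\supp a}\otimes A_{\supp b}\to A_{\supp(a+b)}$, and we grade it by total degree. Write $x_H=\prod_{i\in H}x_i$. For $H\ne\emptyset$ we have
\[
B[1/x_H]=\bigoplus_{a\in\bZ^H\times\mathbf N^{I\setminus H}}A_{H\cup\supp a}\cdot x^a ,
\]
and the summand with $a=0$ is $A_H$.

Choose finitely many generators of each $R$-algebra $A_H$. Let $B'\subset B$ be the subalgebra generated by the $x_i$ and by the elements $g\,x_H$, where $g$ is a chosen generator of $A_H$. It is finitely generated and graded, with $B'_0=R$, so
\[
V:=\bigcup_{i\in I}D_+(x_i)\subset\Proj B'
\]
is quasi-projective. The subring $B'[1/x_H]\subset B[1/x_H]$ contains $A_H$. We thus obtain maps from $V_H:=D_+(x_H)$ to $X_H$, compatible as $H$ varies. The $V_H$ are the intersections of a finite open cover of $V$, so these maps define
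\[
V\simeq\colim_H V_H\longrightarrow|X| .
\]

For $G\subset F$ there is a graded homomorphism $B\to A_F[x_i\mid i\in G]$. It kills the summands with $\supp a\not\subset G$, and on the others it is induced by $A_{\supp a}\to A_F$. The $x_i$ with $i\in G$ have no common zero on $\bP^G$, so we obtain compatible maps $X_F\times\bP^G\to V$. They define $\widetilde X\to V$.

It remains to identify the composite. The preimage of $V_H$ in $X_F\times\bP^G$ is empty unless $H\subset G$. In that case it is $X_F\times\bP^G_H$, where $\bP^G_H=D_+(x_H)$. Hence $\widetilde X$ is the colimit of the schemes $X_F\times\bP^G_H$ over the poset of triples $H\subset G\subset F$. The map $\pi$ is induced by the projections to $X_F$. The composite $\widetilde X\to V\to|X|$ is induced by the maps $X_F\times\bP^G_H\to X_F\to X_H$. The arrows $X_F\to X_H$ are transition maps of the cube and are natural in the triple. They therefore give a homotopy between the two maps to $|X|$.
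\end{proof}

\begin{lem}\label{lem:cube}
The colimit of a finite diagram of affine schemes in $\Sch$ is of the form $|X|$, for a cube $X$ whose nonempty terms occur in the diagram.
\end{lem}

\begin{proof}
By \cite[Variant~4.2.3.16]{Lu}, we may assume that the diagram $i\mapsto T_i$ is indexed by a finite poset $I$. Set $X_F=T_{\min F}$ if $F$ is a chain, and $X_F=\emptyset$ otherwise. This cube is left Kan extended from the nonempty chains, and the map $F\mapsto\min F$ from nonempty chains to $I$ is cofinal.
\end{proof}

\subsection{A transfer principle}

\begin{thm}\label{thm:transfer}
Let $\M$ satisfy \textup{(E)}, and let $\Phi$ be a sheaf of spectra on $\Sch_{/\M}$. Assume one of the following:
\begin{enumerate}
\item[(P)] $\Phi(T)\to\Phi(T\times\bP^n)$ is an equivalence for all $T\to\M$ and all $n$;
\item[(A)] $\Phi(T)\to\Phi(T\times\bA^n)$ is an equivalence for all $T\to\M$ and all $n$.
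\end{enumerate}
If $\Phi(P)=0$ for every map $P\to\M$ from a projective $R$-scheme, then $\Phi(\M)=0$.
\end{thm}

The proof uses two lemmas, both of which will be needed again.

\begin{lem}\label{lem:split}
Let $\Phi$ be a sheaf on $\Sch_{/\M}$, with values in a stable $\infty$-category, which satisfies \textup{(P)} or \textup{(A)}. Then for any cube $X$ with a map $|X|\to\M$, the pullback $\Phi(|X|)\to\Phi(\widetilde X)$ has a retraction.
\end{lem}

\begin{proof}
Under (P) the pullback is a limit of equivalences. Under (A), let $\Delta^G\subset\bP^G$ be the complement of the hyperplane $\sum_{i\in G}x_i=0$. These are affine spaces, and $\Delta^G\subset\Delta^{G'}$ when $G\subset G'$. Restriction gives the retraction
\[
\Phi(\widetilde X)\longrightarrow\varprojlim_{G\subset F}\Phi(X_F\times\Delta^G)\simeq\Phi(|X|).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:exhaust}
Any moduli functor $\M$ is a filtered colimit of moduli functors $K_\alpha=|X_\alpha|$ associated to cubes. If $\M$ satisfies \textup{(E)}, then for each $\alpha$ there are an index $\beta\ge\alpha$, a projective $R$-scheme $P$, and a commutative square
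\begin{equation}\label{eq:square}
\vcenter{\xymatrix{\widetilde X_\alpha\ar[r]\ar[d]_\pi&P\ar[d]\\ K_\alpha\ar[r]&K_\beta .}}
\end{equation}
\end{lem}

\begin{proof}
The sheaf $\M$ is a colimit of affine schemes, and we may take this colimit to be indexed by a poset \cite[Variant~4.2.3.15]{Lu}. Let $K_\alpha$ be the colimit over a finite subset $\alpha$ of this poset. It comes from a cube by Lemma~\ref{lem:cube}.

Factor $\pi$ as $\widetilde X_\alpha\to V\to K_\alpha$ by Proposition~\ref{prop:join}. By (E), the map $V\to\M$ factors through a projective scheme $P$. Since $\M(P)=\varinjlim K_\beta(P)$, the map $P\to\M$ lifts to some $K_\beta$ with $\beta\ge\alpha$. Since $\M(V)=\varinjlim K_\beta(V)$, the two resulting maps $V\to K_\beta$ become homotopic after enlarging $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We have $\Phi(\M)=\varprojlim\Phi(K_\alpha)$. By \eqref{eq:square}, the composite $\Phi(K_\beta)\to\Phi(K_\alpha)\to\Phi(\widetilde X_\alpha)$ factors through $\Phi(P)=0$. The second map has a retraction by Lemma~\ref{lem:split}, so the first is null. The inverse system is therefore pro-zero, and its limit vanishes.
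\end{proof}

\section{Cohomology}

\subsection{Proper base change}

By a complex of $\bZ/n$-modules on $\M$ we mean an object of $\varprojlim_{T\to\M}D^+(T_{\text{\'et}},\bZ/n)$.

\begin{thm}\label{thm:basechange}
Let $R$ be henselian local with residue field $\kappa$, and let $n$ be invertible in $R$. If $\M$ satisfies \textup{(E)}, then $R\Gamma(\M,\cF)\to R\Gamma(\M_\kappa,\cF)$ is an equivalence for every complex $\cF$ of $\bZ/n$-modules on $\M$.
\end{thm}

\begin{proof}
Let $\Phi(T)=\fib\big(R\Gamma(T,\cF)\to R\Gamma(T_\kappa,\cF)\big)$. It satisfies (A) by the homotopy invariance of \'etale cohomology, and it vanishes on projective schemes by proper base change. Apply Theorem~\ref{thm:transfer}.
\end{proof}

\subsection{Coherence, weights, and Hodge theory}

We use the enhanced $\ell$-adic formalism of \cite{LZ}, and write ${}^pH^i$ for perverse cohomology.

\begin{thm}\label{thm:cohomology}
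Let $\M$ be an algebraic stack satisfying \textup{(E)}. Fix a quasi-compact open substack $\U\subset\M$ and an integer $i$. In \textup{(1)} and \textup{(2)}, $\U'$ denotes any sufficiently large quasi-compact open substack containing $\U$.
\begin{enumerate}
\item If $F\in\Coh(\M)$, then the image of $H^i(\U',F)\to H^i(\U,F)$ is a finite $R$-module.
\item Let $R$ be a finite field, let $f\colon\M\to B$ be a map to some $B\in\Sch$, and let $\cF\in D^b_c(\M,\overline{\mathbf Q}_\ell)$ be mixed of weights $\le w$. Then the image of
\[
{}^pH^iRf_*(\cF|_{\U'})\longrightarrow{}^pH^iRf_*(\cF|_{\U})
\]
has weights $\le w+i$. If $\M$ has affine stabilizers and $\cF$ is pure of weight $w$, this image is pure of weight $w+i$, and hence geometrically semisimple.
\item If $R$ is a field of characteristic $0$ and $\M$ is smooth, then the spectral sequence
\[
E_1^{p,q}=H^q(\M,\textstyle\bigwedge^pL_{\M})\Longrightarrow H^{p+q}_{\mathrm{dR}}(\M)
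\]
degenerates at $E_1$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:detect}
Let $\M$, $\U$ and $i$ be as above. Let $\Phi$ be a sheaf on $\Sch_{/\M}$ with values in a stable $\infty$-category with a $t$-structure. Assume that
\begin{enumerate}
\item[(a)] $\Phi$ is uniformly bounded below on affine schemes smooth over $\U$, and it has descent for smooth hypercovers of $\U$ by affine schemes;
\item[(b)] $\Phi(|X|)\to\Phi(\widetilde X)$ has a retraction whenever $X$ is a cube of schemes smooth over $\U$.
\end{enumerate}
Then there are a quasi-compact open $\U'\supset\U$ and a map $P\to\U'$ from a projective $R$-scheme such that
\[
\ker\big(H^i\Phi(\U')\to H^i\Phi(P)\big)\subset\ker\big(H^i\Phi(\U')\to H^i\Phi(\U)\big).
\]
In particular, the image of $H^i\Phi(\U')\to H^i\Phi(\U)$ is a subquotient of $H^i\Phi(P)$.
\end{lem}

\begin{proof}
Choose a smooth hypercover $U_\bullet\to\U$ by affine schemes. Let $K$ be the colimit of the finite diagram formed by $U_0,\dots,U_N$ and their face maps. By (a), the map $H^i\Phi(\U)\to H^i\Phi(K)$ is an isomorphism for $N\gg0$. Write $K=|X|$ as in Lemma~\ref{lem:cube}. By (b), $H^i\Phi(\U)\to H^i\Phi(\widetilde X)$ is injective.

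By Proposition~\ref{prop:join} and (E), the map $\widetilde X\to\M$ factors through a projective scheme $P$. Take $\U'$ to contain $\U$ and the image of $P$. Then $H^i\Phi(\U')\to H^i\Phi(\U)\hookrightarrow H^i\Phi(\widetilde X)$ factors through $H^i\Phi(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cohomology}]
(1) Take $\Phi(T)=R\Gamma(T,F|_T)$. It satisfies (P), so Lemmas~\ref{lem:split} and~\ref{lem:detect} apply. The module $H^i\Phi(P)$ is finite because $F|_P$ is almost perfect and $P$ is projective.

(2) Take $\Phi(T)$ to be the direct image of $\cF|_T$ on $B$, with the perverse $t$-structure. It satisfies (A), so the same lemmas apply. The map $P\to B$ is proper, so $\Phi(P)$ has weights $\le w$ by \cite{De}. Every subquotient of ${}^pH^i\Phi(P)$ then has weights $\le w+i$ \cite[5.3.1, 5.4.1]{BBD}. If $\cF$ is pure and the stabilizers are affine, then $Rf_*(\cF|_\U)$ has weights $\ge w$ by \cite{Su}, so the image is pure. Its geometric semisimplicity is \cite[5.3.8]{BBD}.

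(3) Let $\Phi(T)$ be the derived global sections of the filtered Du Bois complex of $T$. This is the $h$-sheafification of the de Rham complex with its Hodge filtration \cite{DB,HJ}. We use two facts from these references. For smooth $T$, it is the usual filtered de Rham cohomology. For projective $P$, the spaces $H^i\Fil^p\Phi(P)$ are finite dimensional, and
\begin{equation}\label{eq:strict}
H^i\Fil^{p+1}\Phi(P)\longrightarrow H^i\Fil^p\Phi(P)
\end{equation}
is injective. By smooth descent, $\Phi(\M)$ is the filtered complex defining the spectral sequence in (3); see \cite[\S1]{KP}. So it suffices to prove that \eqref{eq:strict} is injective with $\M$ in place of $P$, for all $i$ and $p$.

Each $\Fil^p\Phi$ satisfies hypothesis (a) of Lemma~\ref{lem:detect}. For (b), use the filtered K\"unneth formula $\Phi(X_F\times\bP^G)\simeq\Phi(X_F)\otimes\Phi(\bP^G)$. The quotient map
\[
\Phi(\bP^G)\longrightarrow\Phi(\bP^G)/\Fil^1=R\Gamma(\bP^G,\cO)\simeq R
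\]
is a filtered retraction of the unit, and it is functorial in $G$. Passing to the limit over $G\subset F$ gives (b).

By Lemma~\ref{lem:detect}, the inverse system $\{H^i\Fil^p\Phi(\U)\}_\U$ is pro-isomorphic to a system of finite dimensional spaces. Its higher derived limits vanish \cite{Je}, so
\[
H^i\Fil^p\Phi(\M)=\varprojlim_\U H^i\Fil^p\Phi(\U).
\]
Now suppose that $c\in H^i\Fil^{p+1}\Phi(\M)$ maps to zero in $H^i\Fil^p\Phi(\M)$. By \eqref{eq:strict}, $c$ vanishes on every projective scheme over $\M$. By Lemma~\ref{lem:detect}, it vanishes on every $\U$. Hence $c=0$.
\end{proof}

\section{Existence theorems}

\subsection{A general GAGA theorem}

We treat the formal and analytic theorems together. Fix a noetherian algebraic derived $R$-stack $\Y$, and consider the sheaf of stable $\infty$-categories
\[
\cA(T)=\APerf(T\times_R\Y)
\]
on $\Sch$, where the fiber product is derived.

\begin{thm}\label{thm:gaga}
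Let $c\colon\cA\to\cA'$ be a map of sheaves of stable $\infty$-categories on $\Sch$ such that
\begin{enumerate}
\item[(G1)] $\cA(P)\to\cA'(P)$ is an equivalence for every projective $R$-scheme $P$;
\item[(G2)] $\cA'(T)\to\cA'(T\times\bP^n)$ is fully faithful for all $T$ and $n$.
\end{enumerate}
Then $\cA(\M)\to\cA'(\M)$ is an equivalence for every homogeneous moduli functor $\M$ satisfying \textup{(E)}.
\end{thm}

Note that $\cA$ also satisfies (G2). We call an object of $\cA(T\times\bP^n)$ \emph{constant} if it is pulled back from $\cA(T)$. Let $D_r\subset\bP^n\times\bP^n$ be the $r$-th infinitesimal neighborhood of the diagonal, with projections $p_1,p_2\colon D_r\to\bP^n$.

\begin{lem}\label{lem:stratified}
Let $H\in\cA(T\times\bP^n)$. If $p_1^*H\simeq p_2^*H$ in $\cA(T\times D_r)$ for every $r$, then $H$ is constant.
\end{lem}

\begin{proof}
By Beilinson's decomposition, $H$ is constant if and only if the direct images of $H(-1),\dots,H(-n)$ on $T\times\Y$ vanish. These are almost perfect and commute with base change. By Nakayama's lemma, we may therefore assume that $H\in\APerf(\bP^n_k)$ for an algebraically closed field $k$.

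Let $y\in\bP^n(k)$, with local ring $(\cO_y,\mathfrak m)$. Represent $H_y$ by a minimal complex of finite free $\cO_y$-modules. Restricting the given isomorphism to $p_1^{-1}(y)$ shows that the reduction of this complex modulo $\mathfrak m^{r+1}$ is quasi-isomorphic to a complex of free modules with zero differentials. Minimal complexes are unique up to isomorphism, so the differentials vanish modulo $\mathfrak m^{r+1}$. As $r$ is arbitrary, they vanish. Hence each cohomology sheaf $E$ of $H$ is a vector bundle, and $p_1^*E\simeq p_2^*E$ on every $D_r$.

Let $L\subset\bP^n_k$ be a line. The diagonal is an ample divisor on the surface $L\times L$. By Serre duality and Serre vanishing, a vector bundle on $L\times L$ has the same sections as its restriction to the $r$-th neighborhood of the diagonal, for $r\gg0$. Apply this to the four bundles $\mathcal{H}om(p_a^*E,p_b^*E)$. We find that $p_1^*E\simeq p_2^*E$ on all of $L\times L$. Restriction to a fiber of $p_1$ shows that $E|_L$ is trivial.

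It follows that $E$ is trivial. Indeed, the blowup of $\bP^n$ at a point is a $\bP^1$-bundle over $\bP^{n-1}$. The pullback of $E$ is trivial on its fibers, so it descends to $\bP^{n-1}$, and it is trivial on the exceptional section. Thus all cohomology sheaves of $H$ are trivial bundles, and $R\Gamma(\bP^n_k,H(-j))=0$ for $1\le j\le n$.
\end{proof}

\begin{prop}\label{prop:constant}
In the setting of Theorem~\ref{thm:gaga}, let $E'\in\cA'(\M)$, let $g\colon P\to\M$ be a map from a projective scheme, and let $E\in\cA(P)$ satisfy $cE\simeq g^*E'$. Let $T\in\Sch$ be affine, and let $f\colon T\times\bP^n\to P$ be a map such that $gf$ factors through the projection to $T$. Then $f^*E$ is constant.
\end{prop}

\begin{proof}
Write $Z=T\times\bP^n$ and $Z_r=T\times D_r$. We may replace $P$ by $P\times\bP^n$, the map $f$ by $(f,\mathrm{pr}_{\bP^n})$, and $g$ and $E$ by their pullbacks. Since $Z\to\bP^n$ is affine, we may thus assume that $f$ is affine.

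Fix $r$. The diagonal $Z\subset Z_r$ is a nilpotent thickening, so there is a pushout scheme \cite[Tag 07RT]{SP}
\[
P'=P\sqcup_ZZ_r,\qquad \cO_{P'}=\cO_P\times_{f_*\cO_Z}f_*\cO_{Z_r}.
\]
It has two retractions $q_1,q_2\colon P'\to P$, where $q_a$ restricts to $fp_a$ on $Z_r$. Homogeneity, applied over the affine opens of $P$, gives
\[
\M(P')\simeq\M(P)\times_{\M(Z)}\M(Z_r).
\]
A factorization of $gf$ through $T$ gives a homotopy $gfp_1\simeq gfp_2$ which restricts to the identity on $Z$. Therefore $gq_1\simeq gq_2$.

Via $q_1$, the sheaf $\cO_{P'}$ is a quasi-coherent $\cO_P$-algebra with nilpotent augmentation ideal. It is the union of its finite subalgebras. So $P'=\varprojlim P_\lambda$, where each $q_1\colon P_\lambda\to P$ is finite, and each $P_\lambda$ is projective over $R$. For large $\lambda$, both the map $q_2$ and the homotopy $gq_1\simeq gq_2$ descend to $P_\lambda$. In $\cA'(P_\lambda)$ we then have
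\[
c(q_1^*E)\simeq q_1^*g^*E'\simeq q_2^*g^*E'\simeq c(q_2^*E).
\]
By (G1), $q_1^*E\simeq q_2^*E$ in $\cA(P_\lambda)$. Pulling back along $Z_r\to P_\lambda$ gives $p_1^*f^*E\simeq p_2^*f^*E$. This holds for every $r$, so Lemma~\ref{lem:stratified} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaga}]
\emph{Step 1: Full faithfulness.} For $E_1,E_2\in\cA(\M)$, let
\[
\Phi(T)=\fib\big(\RHom_{\cA(T)}(E_1,E_2)\to\RHom_{\cA'(T)}(cE_1,cE_2)\big).
\]
This sheaf satisfies (P) by (G2), and it vanishes on projective schemes by (G1). So $\Phi(\M)=0$ by Theorem~\ref{thm:transfer}.

\medskip
\noindent\emph{Step 2: The space of algebraizations.} Fix $E'\in\cA'(\M)$. For a moduli functor $K$ over $\M$, let $\Alg(K)$ be the space of pairs consisting of an object $E\in\cA(K)$ and an equivalence $cE\simeq E'|_K$. The functor $\Alg$ takes colimits to limits. By (G1), $\Alg(P)$ is contractible for projective $P$.

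Let $X$ be a cube with a map $|X|\to\M$. The functor
\[
\cA(|X|)=\varprojlim_{G\subset F}\cA(X_F)\longrightarrow\varprojlim_{G\subset F}\cA(X_F\times\bP^G)=\cA(\widetilde X)
\]
is fully faithful, and its image consists of the objects whose components are all constant. The corresponding functor for $\cA'$ is fully faithful by (G2). So $\Alg(|X|)\to\Alg(\widetilde X)$ is the inclusion of the connected components on which $E$ has constant components.

\medskip
\noindent\emph{Step 3: Essential surjectivity.} Write $\M=\varinjlim K_\alpha$ as in Lemma~\ref{lem:exhaust}. For a given $\alpha$, choose a square \eqref{eq:square}. It induces
\[
\xymatrix{\Alg(K_\beta)\ar[r]\ar[d]&\Alg(K_\alpha)\ar@{^{(}->}[d]\\ \ast\simeq\Alg(P)\ar[r]&\Alg(\widetilde X_\alpha).}
\]
By \eqref{eq:square}, each composite $(X_\alpha)_F\times\bP^G\to P\to\M$ factors through $(X_\alpha)_F$. Proposition~\ref{prop:constant} and Step 2 show that the bottom arrow lands in $\Alg(K_\alpha)$. Therefore the top arrow factors through a point. The inverse system $\{\Alg(K_\alpha)\}$ is thus pro-contractible, and its limit $\Alg(\M)$ is contractible. In particular it is nonempty, so $E'$ lies in the essential image of $c$.
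\end{proof}

\subsection{Formal and analytic GAGA}

\begin{cor}\label{cor:formal}
Let $\M$ be a homogeneous moduli functor satisfying \textup{(E)}. If $\Y$ is a noetherian algebraic derived $R$-stack which is complete along $Z\subset|\Y|$, then $\M\times_R\Y$ is complete along the preimage of $Z$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:gaga} with $\cA'(T)=\APerf(T\times_R\widehat\Y)$. Condition (G1) says that projective morphisms are formally proper, which is a case of \cite[Thm.~4.2.1]{HLP}. Condition (G2) holds because $T\times_R\widehat\Y$ is a colimit of affine derived schemes, and pullback to $\bP^n$ is fully faithful over each of them.
\end{proof}

If $\M$ is an algebraic stack of finite type, this conclusion is the definition of formal properness \cite[Def.~1.1.3]{HLP}. Suppose also that $\M$ is flat and that $R$ is a $G$-ring with a dualizing complex. Then $\underline{\Map}_R(\M,\mathscr N)$ is algebraic for every algebraic stack $\mathscr N$ with quasi-affine diagonal, by \cite[Thm.~5.1.1]{HLP}.

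\begin{cor}\label{cor:analytic}
Let $\M$ be a homogeneous moduli functor over $\bC$ satisfying \textup{(E)}. Then
\[
\APerf(\M)\longrightarrow\APerf(\M^{\an}):=\varprojlim_{T\to\M}\APerf(T^{\an})
\]
is an equivalence. If $\M$ is an algebraic stack, then $\Coh(\M)\simeq\Coh(\M^{\an})$, and analytification preserves the cohomology of coherent sheaves.
\end{cor}

\begin{proof}
Take $\Y=\Spec\bC$ and $\cA'(T)=\APerf(T^{\an})$, the category of locally bounded above complexes with coherent cohomology. Condition (G1) is Serre's theorem, in the form for complexes given in \cite{Ha}. Condition (G2) follows from the projection formula and the cohomology of $\cO$ on projective space. For an algebraic stack, analytification is $t$-exact, which gives the last claim.
\end{proof}

Finally, we combine Corollary~\ref{cor:formal} with derived $h$-descent.

\begin{cor}\label{cor:covers}
Let $\M'\to\M$ be a proper, representable, surjective morphism of algebraic stacks. If $\M'$ satisfies \textup{(E)}, then the conclusion of Corollary~\ref{cor:formal} holds for $\M$.
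\end{cor}

\begin{proof}
Let $\M'_\bullet$ be the derived Cech nerve. The classical truncation of $\M'_n$ is proper and representable over $\M'$, so it satisfies (E) by Lemma~\ref{lem:E}. Completeness is unaffected by surjective, almost finitely presented closed immersions \cite[Lem.~2.3.4]{HLP}, so each $\M'_n\times_R\Y$ is complete. The functor $\APerf$ has descent for $h$-covers of locally noetherian derived stacks and of their formal completions \cite[Thm.~3.3.1]{HLP}. The claim follows by totalization.
\end{proof}

This applies in particular to every proper algebraic stack, which has a proper cover by a projective scheme \cite{Ol}.

\section{Applications}

\subsection{Moduli stacks with the extension property}

\begin{thm}\label{thm:examples}
Each of the following is a homogeneous moduli functor satisfying \textup{(E)}.
\begin{enumerate}
\item The stack of flat families of coherent sheaves on $\X$. Here $\X$ is either a proper algebraic space over $R$, or a flat formally proper algebraic stack over a $G$-ring $R$ with a dualizing complex.
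\item The stack of vector bundles on a smooth projective curve $C$ over $R$.
\item The functor $T\mapsto\Perf(X\times T)^{\simeq}$, for $X$ smooth and projective over $R$.
\item The stack of proper flat algebraic spaces, and its substack of curves.
\end{enumerate}
\end{thm}

We use the following form of \cite[5.2.2]{RG}. Let $V$ be open in a noetherian scheme $\overline V$, let $\mathscr Z\to\overline V$ be an algebraic stack of finite type, and let $E$ be a coherent sheaf on $\mathscr Z$ which is flat over $V$. Then there is a $V$-admissible blowup $P\to\overline V$ such that the strict transform of $E$ is flat over $P$. The strict transform is the ordinary pullback modulo the sections supported over the exceptional divisor. It is functorial in $E$ and commutes with smooth pullback on $\mathscr Z$. So the statement for stacks follows from the statement for an atlas.

\begin{proof}
We first check homogeneity. The stacks in (1) and (2) are algebraic, by \cite[Tag 08WC]{SP} and \cite[Thm.~5.2.2]{HLP}. The functor in (3) is a union of open Artin $n$-stacks \cite{TV}. The stack of proper flat algebraic spaces is limit preserving and homogeneous by \cite[Tag 0D1D]{SP}.

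To check (E), let $V$ be open in a projective $R$-scheme $\overline V$, and consider a family over $V$.

(1) Extend the sheaf on $\X\times V$ to a coherent sheaf on $\X\times\overline V$ \cite[Cor.~15.5]{LMB}, and flatten it. The strict transform is a flat family over a projective scheme $P\supset V$ which extends the given one.

(2) Let $E$ be a vector bundle on $C\times V$, and let $\cO(1)$ be ample on $C\times\overline V$. Then $E^\vee$ is a quotient of $\cO(-m)^{\oplus N}$ for some $m$ and $N$. So $E$ is the kernel of a surjection $\cO(m)^{\oplus N}\to Q$ of vector bundles. Extend $Q$ to a coherent quotient of $\cO(m)^{\oplus N}$ on $C\times\overline V$, and flatten it. The kernel of the resulting surjection on $C\times P$ is flat over $P$. Its fibers are subsheaves of vector bundles on smooth curves, so it is a vector bundle. It extends $E$.

(3) Since $X\times V$ has an ample line bundle, a perfect complex on it is represented by a bounded complex $E^\bullet$ of vector bundles. Let $j\colon X\times V\to X\times\overline V$ be the inclusion. By increasing induction on $a$, choose coherent subsheaves $\overline E^a\subset j_*E^a$ which extend $E^a$ and contain $d(\overline E^{a-1})$. Flatten $\bigoplus_a\overline E^a$. The strict transforms form a bounded complex of coherent sheaves on $X\times P$, each flat over $P$. Because $X\times P\to P$ is smooth, each of these sheaves is perfect. The complex is therefore perfect, and it extends $E^\bullet$.

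(4) Let $X\to V$ be proper and flat. By \cite{CLO}, $X$ is a schematically dense open subspace of an algebraic space $\overline X$ which is proper over $\overline V$. Since $X$ is proper over $V$, it is also closed in $\overline X|_V$, so $X=\overline X|_V$. Flatten $\cO_{\overline X}$. Its strict transform defines a closed subspace of $\overline X\times_{\overline V}P$ which is proper and flat over $P$ and extends $X$.

The fiber dimension of a proper flat family is locally constant. So the stack of curves, that is, of families with fibers of dimension at most $1$, is an open and closed substack. It is algebraic \cite[Tag 0D5A]{SP}, and it satisfies (E) by Lemma~\ref{lem:E}.
\end{proof}

\begin{rem}
Lemma~\ref{lem:E} enlarges this list. It adds every closed substack of the stacks above, and the stack of objects in any $R$-linear semiorthogonal component of $\Perf(X)$, which is a retract of (3). Since $B\mathrm{GL}_n$ is a component of the stack of sheaves on $\Spec R$, it also adds $Z/\mathrm{GL}_n$ for every proper algebraic space $Z$ with an action of $\mathrm{GL}_n$.
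\end{rem}

\begin{thebibliography}{AHR}

\bibitem[AH]{AH} J.~Alper and D.~Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.

\bibitem[AHI]{AHI} T.~Annala, M.~Hoyois, and R.~Iwasa, \emph{Algebraic cobordism and a Conner--Floyd isomorphism for algebraic K-theory}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem[AHL]{AHL} J.~Alper, J.~Hall, and D.~B.~Lim, \emph{Coherently complete algebraic stacks in positive characteristic}, arXiv:2309.01388.

\bibitem[AHR]{AHR} J.~Alper, J.~Hall, and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162.

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[CLO]{CLO} B.~Conrad, M.~Lieblich, and M.~Olsson, \emph{Nagata compactification for algebraic spaces}, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem[DB]{DB} P.~Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France \textbf{109} (1981).

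\bibitem[De]{De} P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[GZB]{GZB} A.~Geraschenko and D.~Zureick-Brown, \emph{Formal GAGA for good moduli spaces}, arXiv:1208.2882.

\bibitem[Ha]{Ha} J.~Hall, \emph{GAGA theorems}, J. Math. Pures Appl. \textbf{175} (2023).

\bibitem[HaL]{HaL} J.~Hall and O.~Li, \emph{Finiteness theorems for pseudo-coherent complexes on algebraic stacks}, arXiv:2609.24420.

\bibitem[HJ]{HJ} A.~Huber and C.~J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. \textbf{1} (2014).

\bibitem[HLP]{HLP} D.~Halpern-Leistner and A.~Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. \textbf{159} (2023); arXiv:1402.3204.

\bibitem[Je]{Je} C.~U.~Jensen, \emph{Les foncteurs d\'eriv\'es de $\varprojlim$ et leurs applications en th\'eorie des modules}, Lecture Notes in Math. \textbf{254}, Springer, 1972.

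\bibitem[Ki]{Ki} T.~Kinjo, \emph{Decomposition theorem for good moduli morphisms}, preprint, 2024.

\bibitem[KP]{KP} D.~Kubrak and A.~Prikhodko, \emph{Hodge-to-de Rham degeneration for stacks}, arXiv:1910.12665.

\bibitem[LMB]{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Lu]{Lu} J.~Lurie, \emph{Higher topos theory}, Princeton University Press, 2009.

\bibitem[LZ]{LZ} Y.~Liu and W.~Zheng, \emph{Enhanced six operations and base change theorem for higher Artin stacks}, arXiv:1211.5948.

\bibitem[Ol]{Ol} M.~Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. \textbf{198} (2005).

\bibitem[PY]{PY} M.~Porta and T.~Y.~Yu, \emph{Higher analytic stacks and GAGA theorems}, Adv. Math. \textbf{302} (2016).

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), premi\`ere partie.

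\bibitem[SP]{SP} The Stacks project authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Su]{Su} S.~Sun, \emph{Decomposition theorem for perverse sheaves on Artin stacks over finite fields}, Duke Math. J. \textbf{161} (2012).

\bibitem[Te]{Te} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. \textbf{152} (2000).

\bibitem[To]{To} B.~Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67} (1999).

\bibitem[TV]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007).

\end{thebibliography}

\end{document}
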